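# Multidimensional SDEs with singular drift down to the critical regularity, and a polymer measure in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the martingale problem for stochastic differential equations whose drift is a spatially periodic distribution of any regularity $\beta>-1$ or, for time-independent drifts, of the scaling-critical regularity $\beta=-1$. The drift need not be divergence free or a gradient. It is enhanced by its invariant density and the associated flux. Gaussian drifts admit this enhancement under a square-summability condition, which we show to be sharp. The same method constructs the polymer measure in dimension four for a logarithmically damped white noise potential.

## 1. Introduction

We study the stochastic differential equation
$$\mathrm dX_t=V(t,X_t)\,\mathrm dt+\mathrm dB_t,\qquad X_0=x,\tag{1.1}$$
where $B$ is a Brownian motion in $\mathbb R^d$, $d\ge2$, and $V(t,\cdot)$ is a distribution of Besov–Hölder regularity $\beta<0$. The question is how negative $\beta$ can be. Brownian scaling singles out $\beta=-1$ as the critical value.

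For $\beta>-1/2$ no further information on $V$ is needed [FIR]. Delarue and Diel [DD] reached $\beta>-2/3$ in dimension one. Cannizzaro and Chouk [CC] proved in every dimension that the martingale problem is well posed for $\beta>-2/3$, provided $V$ can be enhanced by one additional object. The extension to Lévy noise in [KP] has the same threshold in the Brownian case.

The results we know below $-2/3$ require a special structure. Gradients are treated by Dirichlet forms [Ma], and divergence-free drifts are treated in [Os, HZ, GP, CHZ]. In [KV] a divergence-free drift in $\mathrm{BMO}^{-1}$ is perturbed by a form-bounded drift, which is a locally square integrable function. A general drift with $\beta>-1$ is in principle within reach of regularity structures [Ha], with a number of stochastic objects that diverges as $\beta\downarrow-1$. At $\beta=-1$ that theory does not apply.

We use only two objects, whatever $\beta$ is: the invariant density $\rho$ and its flux $j$. They put the generator $\mathscr G^V=\partial_t+\frac12\Delta+V\cdot\nabla$ in divergence form, and a *rough drift* (Definition 3.3) records their limits along smooth approximations. There is a subcritical version, for each regularity above $-1$, and a critical, time-independent one.

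**Theorem 1.1.** *Let $V$ be periodic in space, and suppose that it can be enhanced to a subcritical or critical rough drift $\mathcal V$. For every $x$, the martingale problem for (1.1) has a unique solution $\mathbb P^{\mathcal V}_x$. It is strong Markov and depends continuously on $(x,\mathcal V)$.*

The main point is that enhancements exist. Call a centred Gaussian field $V=\sum_{n\in\mathbb Z^d}\hat V(n)e_n$ *symmetric* if its law is invariant under the maps $V\mapsto V(\cdot+y)$ and $V\mapsto-V(-\,\cdot)$, acting on the space variable. For a stationary time-independent field, this says that the covariance matrices of the $\hat V(n)$ are real. A *regularisation* is a sequence $V^N=\sum_n\chi_N(n)\hat V(n)e_n$, where the $\chi_N$ are real, even, finitely supported, uniformly bounded, and converge pointwise to $1$.

**Theorem 1.2.** *Let $V$ be a symmetric Gaussian field satisfying one of the following conditions.*

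**(S)** *The Fourier coefficients are continuous in $t\in[0,T]$ and, for some $\beta>-1$,*
$$[V]_\beta:=\sup_{t,n}\,(1+|n|)^{d/2+\beta}\big(\mathbb E|\hat V(t,n)|^2\big)^{1/2}<\infty .$$

**(C)** *The field is time independent and*
$$[V]_*^2:=\sum_{k\ge0}\ \sup_{1+|n|\ge2^k}(1+|n|)^{d-2}\,\mathbb E|\hat V(n)|^2<\infty .$$

*Then almost surely $V$ has an enhancement $\mathcal V$. For every regularisation, the laws $\mathbb P_x^{V^N}$ of the classical solutions converge weakly to $\mathbb P^{\mathcal V}_x$, uniformly in $x$, in probability. The limit does not depend on the regularisation.*

Condition (S) describes fields of spatial regularity just below $\beta$, so it covers the whole subcritical range. Condition (C) holds if $\mathbb E|\hat V(n)|^2\lesssim|n|^{2-d}(\log|n|)^{-2\gamma}$ for large $n$, with $\gamma>1/2$. For $d=2$ an example is vector-valued white noise damped by the multiplier $(\log(2+|n|))^{-\gamma}$, which has no regularity better than $-1$. The summability in (C) cannot be relaxed.

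**Theorem 1.3.** *Let $V$ be stationary Gaussian, with $\hat V(0)=0$ and with $\hat V(n)$ of covariance $|n|^{2-d}\sigma(|n|)^2(I-n\otimes n/|n|^2)$, where $\sigma\ge0$ is nonincreasing on $[1,\infty)$. Suppose that (C) fails, that is, $\int_1^\infty\sigma(r)^2\,\mathrm dr/r=\infty$. Let $\chi_N=\mathbf 1_{|n|\le N}$. Then the averaged laws $\mathbb E\int_{[0,1]^d}\mathbb P_x^{V^N}\mathrm dx$ have no weakly convergent subsequence.*

For $d=2$, Gräfner and Perkowski [GP] discuss these divergence-free fields with $\gamma>1/2$ and ask what happens at $\gamma=1/2$. Theorem 1.3 shows that, for sharp cut-offs, there is no limit.

In [CC] the polymer measure with white noise potential is built for $d=2,3$. It is the limit of
$$\mathbb Q^N_{T,x}(\mathrm dX)\propto\exp\Big(\int_0^T\xi^N(X_t)\,\mathrm dt\Big)\mathbb W_x(\mathrm dX),$$
where $\mathbb W_x$ is Wiener measure. Anderson operators in the full subcritical regime are studied in [MZ, FMM]. Dimension four is critical. There, [GR, DS] obtain Gaussian fluctuations when the coupling constant vanishes with the cut-off. In the next result the potential is fixed.

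**Theorem 1.4.** *Let $d\ge4$, and let $\xi$ be a centred stationary Gaussian field on $\mathbb T^d$ with*
$$[\xi]_{**}^2:=\sum_{k\ge0}\ \sup_{1+|n|\ge2^k}(1+|n|)^{d-4}\,\mathbb E|\hat\xi(n)|^2<\infty .$$
*For all $T$ and $x$, the measures $\mathbb Q^N_{T,x}$ converge weakly, in probability, to a limit independent of the regularisation. This applies to four-dimensional white noise damped by $(\log(2+|n|))^{-\gamma}$, for every $\gamma>1/2$.*

The gain over [CC] is in regularity, and we pay for it by assuming periodicity in space. Our notion of enhancement also differs from theirs, and we do not prove an inclusion between the two. When both constructions apply to the same approximations they give the same law, since it is the limit of the same classical laws.

Several ingredients are borrowed.

- Passing to divergence form through the invariant density is classical [Os, AL].
- Estimating random objects through their derivative in the noise comes from homogenisation [GO] and from [LOTT, HS]. The Gaussian rotation is due to Maurey and Pisier [Pi].
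- The splitting in Lemma 3.1 is a space-time version of the one used for divergence-free drifts in [HZ].
- Proposition 3.2 uses the commutator structure of [CLMS] and the complex weights of [CRW]. Related estimates for weights with small logarithm in BMO are in [BDGP].
- The test function for Theorem 1.3 follows the resolvent method of [TV], and the ground state approach to the polymer appears in [BDM].

Lemma 5.3, which estimates the full nonlinear enhancement without expanding it, appears to be new.

**Plan of the paper.** Section 2 collects the function spaces. Section 3 solves the generator equation and Section 4 the martingale problem. Section 5 proves Theorems 1.2 and 1.3, and Section 6 constructs the polymer measure.

**Notation.** Functions on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ are identified with periodic functions on $\mathbb R^d$, and $e_n(x)=e^{2\pi i n\cdot x}$. We write $\|\cdot\|_q$ for the $L^q$ norm over a period and $\langle f\rangle_B$ for the average over $B\subset\mathbb R^d$. Constants in $\lesssim$ depend only on $d$, $T$ and the fixed exponents, unless stated otherwise.

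## 2. Besov spaces and weighted estimates

### 2.1. Parabolic Besov spaces

On $\mathbb R/2T\mathbb Z\times\mathbb T^d$, let $\Delta_k$ be Littlewood–Paley blocks for the parabolic scaling, with symbols even in each variable. Put
$$\|f\|_{B^s_q}=\sup_k2^{ks}\|\Delta_kf\|_{L^\infty_tL^q_x},\qquad \mathscr C^s=B^s_\infty .$$
We use the following standard facts. Their proofs [BCD, Chapter 2] rely only on the inequalities of Young, Hölder and Bernstein, and are unchanged for these norms.

The operators $\nabla$ and $\partial_t$ lose one and two derivatives, and $(\frac12\Delta\pm\partial_t)^{-1}$ gains two on distributions of mean zero. Also $L^\infty_tL^q_x\subset B^0_q$ and $B^s_q\subset\mathscr C^{s-d/q}$.

Write $fg=f\prec g+f\circ g+f\succ g$ for Bony's decomposition, and $f\preceq g=f\prec g+f\circ g$. Let $f,g$ have regularities $s_1,s_2$, one in the scale $\mathscr C$ and the other in the scale $B_q$. Then $f\prec g\in B_q^{s_2+\min(s_1,0)}$ if $s_1\neq0$, and $f\circ g\in B_q^{s_1+s_2}$ if $s_1+s_2>0$, with the corresponding bilinear bounds.

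### 2.2. Carleson norms and weights

Fix an even probability density $\varphi\in C_c^\infty(B(0,1))$. For a kernel $\psi$ put $\psi_k=2^{kd}\psi(2^k\cdot)$, and let $S_kf=\varphi_k*f$. For a sequence $G=(G_k)_{k\ge0}$ of functions on $\mathbb T^d$, define
$$\|G\|_{\mathscr B}^2=\sup_{l\ge0,\,x}\Big\langle\sum_{k\ge l}|G_k|^2\Big\rangle_{B(x,2^{-l})}.$$
We need four results from harmonic analysis.

**(H1)** (John–Nirenberg [St2].) If $\|U\|_{\rm BMO}$ is small enough, then $\langle e^{8d|U-\langle U\rangle_B|}\rangle_B\lesssim1$ for all balls. Moreover,
$$|S_kU(y)-\langle U\rangle_{B(x,2^{-l})}|\lesssim(1+l-k)\|U\|_{\rm BMO}\qquad(k\le l,\ |x-y|\le3\cdot2^{-k}).$$
In particular, $|e^{-U}|^q$ has bounded $A_q$ characteristic for $2\le q\le2d$. If $U$ is also periodic with mean zero, then $\|e^{\pm U}\|_{8d}\lesssim1$ and $|e^{\pm S_kU}|\lesssim2^k$.

**(H2)** (Carleson [St2].) $\sum_k\int_{\mathbb R^d}|S_kf|^2|G_k|^2\lesssim\|G\|_{\mathscr B}^2\|f\|^2_{L^2(\mathbb R^d)}$.

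**(H3)** Let $1<q<\infty$ and $\omega_1,\omega_2\in A_q$. A Calderón–Zygmund operator $R$ is bounded on $L^q(\omega_1)$ [St2]. It also satisfies Bloom's inequality [HLW, LOR]:
$$\|[R,K]\|_{L^q(\omega_1)\to L^q(\omega_2)}\le C\sup_B\frac{\langle|K-\langle K\rangle_B|\rangle_B}{\langle(\omega_1/\omega_2)^{1/q}\rangle_B}.$$
The constants depend on the weights only through bounds on their $A_q$ characteristics.

**(H4)** [MW] Let $1<p<d$ and $1/q=1/p-1/d$. Then $\|\omega\,(|\cdot|^{1-d}*f)\|_{L^q}\le C\|\omega f\|_{L^p}$, where $C$ depends on $\omega$ only through a bound on $\sup_B\langle\omega^q\rangle_B^{1/q}\langle\omega^{-p'}\rangle_B^{1/p'}$.

Let $\mathcal Q=\nabla\Delta^{-1}$, which annihilates constants, and $\mathcal P=\mathcal Q\nabla\cdot$. By a smooth partition of unity, $\mathcal Q$ acts on periodic functions as convolution on $\mathbb R^d$ with a compactly supported kernel of size $|x|^{1-d}$. Likewise $\mathcal P$ acts as a Calderón–Zygmund operator with compactly supported kernel. So (H3) and (H4) apply to these operators on $\mathbb T^d$.

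The odd vector field $\theta(x)=\int_{1/2}^2r^{-d-1}x\,\varphi(x/r)\,\mathrm dr$ satisfies $\nabla\cdot\theta=\varphi_1-\varphi_{-1}$. Telescoping gives
$$f=S_1S_0f+\sum_{k\ge1}2^{-k}(\nabla\cdot\theta_k)*S_kf.\tag{2.1}$$

**Lemma 2.1.** *Let $U$ be a complex function on $\mathbb T^d$ with mean zero and small BMO norm, and let $G$ be a scalar sequence. The series $H=\sum_{k\ge1}\theta_k*(e^{S_kU}G_k)$ converges in $L^2$, with $\|H\|_2\lesssim\|G\|_{\mathscr B}$. For every ball,*
$$\big\langle|H-\langle H\rangle_B|^2\big\rangle_B^{1/2}\lesssim\|G\|_{\mathscr B}\,|e^{\langle U\rangle_B}|.$$

*Proof.* Let $u=\operatorname{Re}U$ and $B=B(x,2^{-l})$. On $B$, the terms with $k\ge l$ depend only on values in $3B$. There, Jensen's inequality gives $|e^{S_kU}|\le S_k(\mathbf 1_{4B}e^u)$. Since $\sum_k|\hat\theta(2^{-k}\cdot)|^2$ is bounded, Plancherel's theorem, (H2) and (H1) give
$$\int_B\Big|\sum_{k\ge \max(l,1)}\theta_k*(e^{S_kU}G_k)\Big|^2\lesssim\sum_{k\ge l}\int_{3B}|e^{S_kU}G_k|^2\lesssim\|G\|_{\mathscr B}^2\,|B|\,e^{2\langle u\rangle_B}.$$
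Taking $l=0$ proves convergence and the $L^2$ bound. By periodicity this also settles balls of radius at least $1$.

By (H1), a term with $k<l$ has gradient $\lesssim2^k2^{(l-k)/2}\|G\|_{\mathscr B}e^{\langle u\rangle_B}$ on $B$. Its oscillation on $B$ therefore carries the summable factor $2^{(k-l)/2}$. Other radii are comparable to dyadic ones. ∎

We will also use Cauchy's estimate: a bounded holomorphic map on a complex Banach ball is Lipschitz on the ball of half the radius. For bounded operator-valued maps, holomorphy can be checked on matrix coefficients between smooth functions.

## 3. Solving the generator equation

In the subcritical case let $\mathbb M=\mathbb R/2T\mathbb Z\times\mathbb T^d$, and extend drifts from $[0,T]$ by even reflection in time. In the critical case let $\mathbb M=\mathbb T^d$, and drop all time derivatives.

For a smooth drift $Z$ on $\mathbb M$, the Fokker–Planck equation has a positive smooth solution $\rho$ on $\mathbb M$, unique up to a constant factor. We write the equation as
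$$\partial_t\rho+\nabla\cdot j=0,\qquad j=\rho Z-\tfrac12\nabla\rho.\tag{3.1}$$
Define
$$\mathcal L^\pm u=\tfrac12\nabla\cdot(\rho\nabla u)\pm(\rho\,\partial_tu+j\cdot\nabla u).$$
Then $\rho\,\mathscr G^Z=\mathcal L^+$. In each case we choose a Banach space $\mathscr X$ and a lift $\mathcal F(Z)\in\mathscr X$ that controls $\mathcal L^\pm$.

### 3.1. The subcritical case

Fix $\alpha\in(0,1)$. Let $\mathscr X$ be the closure in $\mathscr C^\alpha\times\mathscr C^{\alpha-1}$ of the smooth pairs $F=(\varrho,j)$ with $\partial_t\varrho+\nabla\cdot j=0$ and $\int_{\mathbb T^d}\varrho(t,x)\,\mathrm dx=0$. Put $\rho=1+\varrho$. The lift is $\mathcal F(Z)=(\rho-1,j)$, with $\rho$ normalised to have mean one.

**Lemma 3.1.** *For $|s-1|<\alpha$, the map $(F,u)\mapsto\mathcal L^\pm u-(\frac12\Delta\pm\partial_t)u$ extends to a bounded bilinear map $\mathscr X\times B^s_q\to B_q^{s-2}$.*

*There is $\varepsilon_0>0$ such that, for $\|F\|\le\varepsilon_0$ and $s\in\{1,1+\alpha/2\}$, we have $|\varrho|\le\frac12$, and $\mathcal L^\pm$ is an isomorphism between the mean-zero subspaces of $B^s_q$ and $B_q^{s-2}$. Its inverse is uniformly bounded and Lipschitz in $F$.*

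*Proof.* The conservation law gives
$$\varrho\,\partial_tu+j\cdot\nabla u=\partial_t(\varrho\preceq u)+\nabla\cdot(j\preceq u)+\varrho\succ\partial_tu+j\succ\nabla u.$$
By Bony's estimates, $\varrho\preceq u\in B^s_q$ and $j\preceq u\in B_q^{s+\alpha-1}$. The last two terms lie in $B_q^{s-2}$, and $\varrho\nabla u\in B_q^{s-1}$. This proves the first claim. The range of $\mathcal L^\pm$ has mean zero, so the second claim follows from a Neumann series. ∎

### 3.2. The critical case

Now $\log\rho$ need not stay bounded, and the flux must be measured relative to the local size of $\rho$. Consider pairs $F=(U,J)$, where $U$ has mean zero and $J$ is a sequence of vector fields. Set
$$\|F\|=\big\|(2^{-k}\nabla S_kU,\ J_k)_{k\ge0}\big\|_{\mathscr B}.$$
Apply (2.1) to $U$, and use Lemma 2.1 with trivial weight. This gives $\|U\|_{\rm BMO}\lesssim\|F\|$. Let $\mathscr X$ be the completion of the pairs with $U$ and the $J_k$ smooth and only finitely many $J_k$ nonzero. Normalise $\rho=e^U$ by $\int U=0$, and set
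$$\mathcal F(Z)=\big(U,\ (2^{-k}e^{-S_kU}S_kj)_{k\ge0}\big).$$

For any small $F$ in the complexification of $\mathscr X$, define $\rho=e^U$, $m=S_1(e^{S_0U}J_0)$, and the antisymmetric matrix
$$K^{ab}=\sum_{k\ge1}\Big(\theta^a_k*(e^{S_kU}J^b_k)-\theta^b_k*(e^{S_kU}J_k^a)\Big).$$
On a small ball, the maps $F\mapsto\rho^{\pm1}\in L^{8d}$, $m\in L^\infty$ and $K\in L^2$ are bounded and holomorphic. For $K$, this holds because the partial sums are holomorphic, uniformly bounded and convergent, by Lemma 2.1.

If $F=\mathcal F(Z)$, then (2.1) and $\nabla\cdot j=0$ give
$$j^b=m^b+\sum_a\partial_aK^{ab},\qquad\nabla\cdot m=0.\tag{3.2}$$
We can therefore extend the definition of $\mathcal L^\pm$ to all small $F$ by
$$\mathcal L^\pm u=\nabla\cdot\big((\tfrac12\rho\pm K)\nabla u\big)\pm m\cdot\nabla u.$$
On vector fields, define
$$A_\pm f=f-\mathcal Pf+\rho^{-1}\mathcal P(\rho f)\pm2\rho^{-1}\big(\mathcal Cf+\mathcal Q(m\cdot f)\big),\qquad(\mathcal Cf)^c=\sum_{a,b}[\mathcal P_{ca},K^{ab}]f^b.$$
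Since $\mathcal P_{ca}\partial_bu$ is symmetric in $a,b$, we have $\mathcal C\nabla u=\mathcal P(K\nabla u)$. Hence
$$A_\pm\nabla u=2\rho^{-1}\mathcal Q\,\mathcal L^\pm u,\qquad u\in W^{1,2d}.\tag{3.3}$$

**Proposition 3.2.** *There is $\varepsilon_0>0$ with the following properties on the complex ball $\|F\|<2\varepsilon_0$. For $2\le q\le2d$, the operators $\rho^{-1}\mathcal P\rho$ and $A_\pm^{-1}$ are uniformly bounded on $L^q$ and holomorphic in $F$. Moreover, $|\int\rho-1|\le\frac12$ and*
$$\|\rho^{-1}\mathcal Q(\rho f)\|_{2d}\lesssim\|f\|_d.\tag{3.4}$$

*Proof.* By (H1) and (H3), $\rho^{-1}\mathcal P\rho$ is bounded on $L^q$. Apply Bloom's inequality with $\omega_1=1$ and $\omega_2=|\rho|^{-q}$. Lemma 2.1 and the bound $|e^{\langle U\rangle_B}|\le\langle|\rho|\rangle_B$ show that $\rho^{-1}\mathcal C$ is bounded on $L^q$.

By Young's inequality, $\mathcal Q:L^{q_1}\to L^{q_2}$ is bounded whenever $1/q_1-1/q_2<1/d$. Together with $\|\rho^{\pm1}\|_{8d}\lesssim1$, this bounds $f\mapsto\rho^{-1}\mathcal Q(m\cdot f)$ on $L^q$. Taking $(q_1,q_2)=(8d/9,8d/3)$ gives (3.4).

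Thus $A_\pm$ is bounded on a fixed ball, and its matrix coefficients are holomorphic. At $F=0$ we have $A_\pm=I$ and $\rho=1$. By Cauchy's estimate, $\|A_\pm-I\|\le\frac12$ and $|\int\rho-1|\le\frac12$ on a smaller ball. ∎

### 3.3. Rough drifts and the resolvent

We now treat both cases together, with real $F$.

**Definition 3.3.** A *rough drift* is a limit $\mathcal V=(F,g)$, in $\mathscr X\times C(\mathbb M,\mathbb R^d)$, of pairs $(\mathcal F(Z^N),g^N)$ with $Z^N,g^N$ smooth and $\|\mathcal F(Z^N)\|\le\varepsilon_0$. It is an *enhancement* of $V$ if these can be chosen so that $Z^N+g^N\to V$ as distributions.

There is no restriction on the size of $g$, which will carry the low frequencies of $V$.

In the subcritical case, let $\mathscr E=\mathscr C^{1+\alpha/2}$ and $\mathscr Y=\mathscr C^{\alpha/2-1}$. In the critical case, let $\mathscr E=W^{1,2d}$ and
$$\|y\|_{\mathscr Y}=\inf\{\|f_1\|_d+\|f_2\|_{2d}:\ y=\rho f_1+\nabla\cdot(\rho f_2)\}.$$
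The domain $\mathcal D$ consists of those $u\in\mathscr E$ for which $\mathcal L^+u+\rho g\cdot\nabla u=\rho f$ with $f\in C(\mathbb M)$. For such $u$ we set $\mathscr G^{\mathcal V}u=f$.

**Proposition 3.4.** *Let $\lambda\ge1+\|g\|_\infty^2$, $v\in\mathscr E$, and $y=\rho(\lambda v-g\cdot\nabla v)-\mathcal L^+v$. Then $\|v\|_{\mathscr E}\le C_\lambda\|y\|_{\mathscr Y}$, where $C_\lambda$ does not depend on $\mathcal V$.*

*Proof.* Let $|v|_w$ denote $\|v\|_\infty+\|\nabla v\|_\infty$ in the subcritical case and $\|v\|_{W^{1,d}}$ in the critical case. By Lemma 3.1, or by (3.3) and Proposition 3.2,
$$\|v\|_{\mathscr E}\lesssim\|\mathcal L^+v\|_{\mathscr Y}+|v|_w\le C_\lambda(\|y\|_{\mathscr Y}+|v|_w).\tag{3.5}$$

For smooth data, (3.1) gives $\int v\,\mathcal L^+v=-\frac12\int\rho|\nabla v|^2$. The identity extends by approximation. In the subcritical case this uses Lemma 3.1 with $s=1+\alpha/4$. In the critical case it uses $K\in L^2$ and $\nabla v\in L^4$. Testing the equation with $v$, and using $|g||v||\nabla v|\le\frac14|\nabla v|^2+|g|^2v^2$, we obtain
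$$\int\rho\,\big(v^2+\tfrac14|\nabla v|^2\big)\le\int yv\lesssim\|y\|_{\mathscr Y}\|v\|_{\mathscr E}.$$
Since $\int\rho^{-1}\lesssim1$, interpolation gives, for every $\delta>0$,
$$|v|_w\le\delta\|v\|_{\mathscr E}+C_\delta(\|v\|_1+\|\nabla v\|_1)\le\delta\|v\|_{\mathscr E}+C'_\delta\|y\|_{\mathscr Y}^{1/2}\|v\|_{\mathscr E}^{1/2}.$$
Insert this into (3.5) and take $\delta$ small. ∎

**Theorem 3.5.** *For $\lambda>1+\|g\|^2_\infty$ and $f\in C(\mathbb M)$, the equation $\lambda u-\mathscr G^{\mathcal V}u=f$ has a unique solution $u=R_\lambda f\in\mathcal D$. The operator $\lambda R_\lambda$ is a positive contraction, and $\mathcal D$ is dense in $C(\mathbb M)$. If $\mathcal V^N\to\mathcal V$, then $R^N_\lambda f\to R_\lambda f$ uniformly.*

*Proof.* Uniqueness follows from Proposition 3.4. Suppose that $\mathcal V^N\to\mathcal V$ and that $u^N$ solves the equation for $\mathcal V^N$. The $u^N$ are bounded in $\mathscr E$. A subsequence converges in $\mathscr C^{1+\alpha/4}$ in the subcritical case, and uniformly and weakly in $W^{1,2d}$ in the critical case. Its limit lies in $\mathscr E$. It solves the equation for $\mathcal V$, by Lemma 3.1 or by the $L^2$ convergence of $\rho^N$ and $K^N$. By uniqueness, the whole sequence converges.

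Apply this first to the smooth pairs of Definition 3.3, for which the classical resolvent solves the equation. This gives existence, positivity and contractivity. Applied to general $\mathcal V^N$, it gives continuity.

For density, take a smooth $\phi$ and put $y=\rho(\lambda\phi-g\cdot\nabla\phi)-\mathcal L^+\phi$. It suffices to approximate $y$ in $\mathscr Y$ by functions $\rho f$ with $f$ continuous, because Proposition 3.4 then gives $R_\lambda f\to\phi$.

In the subcritical case $y\in\mathscr C^{\alpha-1}$. Hence $y$ is a $\mathscr Y$-limit of smooth functions, and we divide these by $\rho$.

In the critical case, (3.3) gives $\mathcal L^+\phi=\frac12\nabla\cdot(\rho A_+\nabla\phi)$. Thus $y=\rho f_1+\nabla\cdot(\rho f_2)$ with $f_1\in L^d$ and $f_2\in L^{2d}$. Approximate $f_2$ in $L^{2d}$ by $\rho^{-1}Y$ with $Y$ smooth. Then approximate $f_1+\rho^{-1}\nabla\cdot Y$ in $L^d$ by a continuous $f$. ∎

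## 4. The martingale problem

**Definition 4.1.** A probability measure on $C([0,\infty),\mathbb R^d)$ solves the martingale problem for $\mathcal V$, starting at $x$, if $X_0=x$ almost surely and
$$u(t,X_t)-\int_0^t\mathscr G^{\mathcal V}u(s,X_s)\,\mathrm ds$$
is a martingale for every $u\in\mathcal D$. In the critical case, $u$ does not depend on $t$.

*Proof of Theorem 1.1.* A continuous path is determined by its starting point and its projection to $\mathbb T^d$, and it depends continuously on them. We may therefore work on $\mathbb M$, with the process $(t,X_t)$ in the subcritical case.

By Theorem 3.5 and the Hille–Yosida theorem, $\mathscr G^{\mathcal V}$ generates a Feller semigroup. It is conservative because $\mathscr G^{\mathcal V}1=0$. The associated càdlàg process is strong Markov and solves the martingale problem [EK, Theorem 4.2.7]. The martingale problem for the generator of a Feller semigroup has a unique solution [EK, Theorem 4.4.1].

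Let $(x^N,\mathcal V^N)\to(x,\mathcal V)$. Convergence of the resolvents implies convergence of the semigroups, and hence of the laws in Skorokhod space [EK, Theorems 1.6.1 and 4.2.5]. For smooth pairs, these laws are those of the classical solutions with drift $Z^N+g^N$. Continuous paths form a closed subset of Skorokhod space. So the limit has continuous paths, its time coordinate is $t$ in the subcritical case, and the convergence holds for the locally uniform topology. ∎

By compactness of $\mathbb T^d$, the convergence $\mathbb P_x^{\mathcal V^N}\to\mathbb P^{\mathcal V}_x$ is uniform in $x$, in the Prokhorov metric.

## 5. Enhancement of Gaussian drifts

In case (C), write $[\,\cdot\,]=[\,\cdot\,]_*$. In case (S), choose exponents with
$$-1<\alpha-1<-d/p<\beta'<\min(\beta,0),$$
so that $p>d$, and write $[\,\cdot\,]=[\,\cdot\,]_{\beta'}$.

### 5.1. Analytic part

Restricted to any finite-dimensional space of trigonometric polynomials on $\mathbb M$, the lift $\mathcal F$ is $C^1$. Indeed, the Fokker–Planck operator is an isomorphism between mean-zero Hölder spaces, so the implicit function theorem applies.

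Let $\rho w$ be the derivative of $\rho$ in the direction $h$. Differentiating (3.1) gives
$$\dot j=wj+\rho\,(h-\tfrac12\nabla w),\qquad\mathcal L^-w=\nabla\cdot(\rho h).\tag{5.1}$$
These equations involve $Z$ only through $\mathcal F(Z)$. This is what lets the estimates close.

Let $W$ be a centred, spatially stationary Gaussian trigonometric polynomial. Write $W=\Lambda\zeta$, with $\Lambda$ linear and $\zeta$ a standard Gaussian vector, and put $\mathcal H=\{\Lambda z:|z|\le1\}$. For a real linear functional $\ell$,
$$\big(\mathbb E\,\ell(W)^2\big)^{1/2}=\sup_{h\in\mathcal H}|\ell(h)|.\tag{5.2}$$
Distinct Fourier modes of $W$ are uncorrelated. Hence the projection $h_I$ of $h\in\mathcal H$ onto a set $I$ of spatial frequencies satisfies, at each time,
$$\|h_I\|_{L^2(\mathbb T^d)}\le\sup_{n\in I}\big(\mathbb E|\hat W(n)|^2\big)^{1/2}.\tag{5.3}$$

**Proposition 5.1.** *Let $Z,Z'$ be deterministic trigonometric polynomials whose lifts have norm at most $\varepsilon_0$. Then*
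$$\mathbb E\|D\mathcal F(Z)W\|\lesssim[W],\qquad\mathbb E\big\|\big(D\mathcal F(Z)-D\mathcal F(Z')\big)W\big\|\lesssim[W]\,\|\mathcal F(Z)-\mathcal F(Z')\|.$$

*Proof in the subcritical case.* Let $h\in\mathcal H$. By (5.3) and Bernstein's inequality, its $k$-th spatial dyadic block has $L^\infty_tL^p_x$ norm $\lesssim2^{-k(\beta'+d/p)}[W]$. Summing gives $\|h\|_{L^\infty_tL^p_x}\lesssim[W]$.

Equation (5.1) and the normalisation $\int_{\mathbb M}\rho w=0$ determine $w$. By Lemma 3.1, $\|w\|_{B^1_p}\lesssim\|h\|_{L^\infty_tL^p_x}$. Write
$$D\mathcal F(Z)h=(\rho w,\ w\prec j+z),\qquad z=j\preceq w+\rho\,(h-\tfrac12\nabla w).\tag{5.4}$$
Bony's estimates give $z\in B^0_p$. Thus $h\mapsto(w,z)$ is bounded from $L^\infty_tL^p_x$ to $\mathscr C^{1-d/p}\times\mathscr C^{-d/p}$. By the same estimates, this operator is Lipschitz in $\mathcal F(Z)$.

Now take $h=W$. By (5.2), we obtain pointwise bounds on the variances of $\Delta_kw$ and $\Delta_kz$. Since $\alpha<1-d/p$, equivalence of Gaussian moments and Besov embedding give
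$$\mathbb E\big(\|w\|_{\mathscr C^\alpha}+\|z\|_{\mathscr C^{\alpha-1}}\big)\lesssim[W].$$
The same argument bounds $(w-w',z-z')$, with the extra factor $\|\mathcal F(Z)-\mathcal F(Z')\|$. Both claims now follow from (5.4). ∎

In the critical case no regularity can be given up, and the last step is replaced by the following lemma.

**Lemma 5.2.** *Let $\Phi$ be a linear map from smooth vector fields to sequences of continuous functions. Suppose that, for $q\in\{2,2d\}$ and all $k$,*
$$\|(\Phi h)_k\|_q+2^{-kd/q}\|(\Phi h)_k\|_\infty\le2^{-k}\|h\|_q.\tag{5.5}$$
*Then $\mathbb E\|\Phi W\|_{\mathscr B}\lesssim[W]_*$.*

*Proof.* Write $[W]_*^2=\sum_k\sigma_k^2$ as in (C), and put $\tilde\sigma_l=\sum_{k\le l}2^{(k-l)/2}\sigma_k$. The sequence $\sigma_k$ is nonincreasing. Therefore
$$\sum_l\tilde\sigma_l^2\lesssim[W]_*^2,\qquad\tilde\sigma_l\lesssim(l+1)^{-1/2}[W]_*.\tag{5.6}$$

Split $h\in\mathcal H$ as $h'+h''$, where $h'$ contains the frequencies with $1+|n|\ge2^l$. Use (5.3) and $d\ge2$ for $h'$. For $h''$, use (5.3) and Bernstein's inequality on each dyadic block. This gives
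$$\|h'\|_2\le2^{l(1-d/2)}\sigma_l,\qquad\|h''\|_{2d}\lesssim\sum_{k<l}2^{k/2}\sigma_k\le2^{l/2}\tilde\sigma_l.\tag{5.7}$$

For a dyadic cube $Q$ of side $2^{-l}$, let $N_Q(G)=\langle\sum_{k\ge l}|G_k|^2\rangle_Q^{1/2}$. Note that $N_Q(G)\le2^{ld/q}\sum_{k\ge l}\|G_k\|_q$ for $q\ge2$. Applying (5.5) with $q=2$ to $h'$ and with $q=2d$ to $h''$, we find
$$\|(\Phi h)_l\|_\infty+N_Q(\Phi h)\lesssim\tilde\sigma_l\qquad(h\in\mathcal H).$$

The bound on the first term, with (5.2) and (5.6), gives $\mathbb E\,N_Q(\Phi W)\lesssim[W]_*$. The bound on the second shows that $N_Q(\Phi\Lambda\zeta)$ is a $C\tilde\sigma_l$-Lipschitz function of $\zeta$. Gaussian concentration and (5.6) yield
$$\mathbb P\big(N_Q(\Phi W)>(C+r)[W]_*\big)\le e^{-c(l+1)r^2}.$$
There are $2^{ld}$ such cubes in $\mathbb T^d$, and $\|G\|_{\mathscr B}\lesssim\sup_QN_Q(G)$. Sum over all cubes for large $r$, and integrate the resulting tail bound. ∎

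*Proof of Proposition 5.1 in the critical case.* For complex $F$ with $\|F\|<2\varepsilon_0$, define $w$ of mean zero by
$$\nabla w=2\mathcal PA_-^{-1}\rho^{-1}\mathcal P(\rho h).$$
Put $\psi(y)=\varphi_k(x-y)(w(y)-S_kw(x))$, and
$$\dot J_k^b(x)=2^{-k}e^{-S_kU(x)}\Big[S_k\big(\rho(h^b-\tfrac12\partial_bw)\big)(x)+\int_{\mathbb R^d}\Big(m^b\psi-\sum_aK^{ab}\partial_a\psi\Big)\Big].$$
Let $(\Phi(F)h)_k=(2^{-k}S_k\nabla w,\dot J_k)$. By (3.2), (3.3) and (5.1), for $F=\mathcal F(Z)$ this is the sequence whose $\mathscr B$ norm is $\|D\mathcal F(Z)h\|$.

Let $B=B(x,2^{-k})$ and $D=\langle|h|^2+|\nabla w|^2\rangle_B^{1/2}$. We estimate the three terms in the bracket.

- By (H1) and Cauchy–Schwarz, the first is $\lesssim|e^{\langle U\rangle_B}|D$.
- By Poincaré's inequality, $\int|\psi|\lesssim2^{-k}D$. So the second is $\lesssim2^{-k}D$.
- Poincaré's inequality also gives $\langle|\nabla\psi|^2\rangle_B^{1/2}\lesssim2^{kd}D$. We may subtract $\langle K\rangle_B$ from $K$, so by Lemma 2.1 the third is $\lesssim|e^{\langle U\rangle_B}|D$.

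By (H1), $|e^{-S_kU(x)}|\lesssim\min(|e^{-\langle U\rangle_B}|,2^k)$. Hence
$$|(\Phi(F)h)_k(x)|\lesssim2^{-k}\big\langle|h|^2+|\nabla w|^2\big\rangle^{1/2}_{B(x,2^{-k})}.$$
Proposition 3.2 gives $\|\nabla w\|_q\lesssim\|h\|_q$ for $q=2,2d$. So $\Phi(F)$ satisfies (5.5) up to a constant, uniformly on the complex ball.

Each value $(\Phi(F)h)_k(x)$ is holomorphic in $F$. Apply Cauchy's formula pointwise and then Minkowski's inequality. For $\|F\|,\|F'\|\le\varepsilon_0$, this shows that $\Phi(F)-\Phi(F')$ satisfies (5.5) up to a factor $C\|F-F'\|$. Lemma 5.2 gives both claims. ∎

### 5.2. Stochastic part

Proposition 5.1 applies only where the lift is already small. The next lemma shows that, in the presence of symmetry, this is enough.

**Lemma 5.3.** *Let a compact group $\Gamma$ act continuously, by linear isometries, on a Banach space $\mathcal B$, with $\int_\Gamma\gamma f\,\mathrm d\gamma=0$ for all $f\in\mathcal B$. Let $\Psi:\mathbb R^M\to\mathcal B$ be $C^1$ with $\Psi(0)=0$, and let $\zeta$ be standard Gaussian. Assume that*

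1. *the law of $\Psi(t\zeta)$ is $\Gamma$-invariant for every $t\in[0,1]$;*
2. *$\mathbb E\|D\Psi(z)\zeta\|\le\eta$ for every $z$ with $\|\Psi(z)\|\le1$.*

*Then $\mathbb E\min(1,\|\Psi(\zeta)\|)\le340\,\eta$.*

*Proof.* We may assume $0<340\eta<1$. Fix $t\in[0,1]$ and let $\zeta'$ be an independent copy of $\zeta$. Put
$$\zeta_\tau=\zeta\cos\tau+\zeta'\sin\tau,\qquad Y_\tau=\Psi(t\zeta_\tau),\qquad I=\int_0^{\pi/2}\mathbf 1_{\{\|Y_\tau\|\le1\}}\|\dot Y_\tau\|\,\mathrm d\tau.$$
For each $\tau$, the vector $\dot\zeta_\tau$ is standard Gaussian and independent of $\zeta_\tau$. So assumption 2 gives $\mathbb EI\le2\eta$.

Let $H_\tau=\min(1,\|Y_\tau\|)$ and $\mu(t)=\mathbb EH_0$. We have $|H_{\pi/2}-H_0|\le I$, and the two endpoints are independent with the same law. Hence
$$\mathbb E|H_0-\mu(t)|\le2\eta.\tag{5.8}$$

Suppose that $\mu(t)\le1/10$. By Markov's inequality, with probability at least $3/5$ both $\|Y_0\|\le1/2$ and $I\le10\eta$. On this event the path cannot leave the unit ball, so $\|Y_{\pi/2}-Y_0\|\le10\eta$. By Fubini's theorem there is a deterministic $f$ with
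$$\mathbb P\big(\|Y_{\pi/2}-f\|\le10\eta\big)\ge3/5.$$
By assumption 1, the same holds with $\gamma f$ in place of $f$. The two events intersect, so $\|f-\gamma f\|\le20\eta$. Averaging over $\Gamma$ gives $\|f\|\le20\eta$. Therefore $\mathbb P(H_0\le30\eta)\ge3/5$, and (5.8) gives $\mu(t)\le34\eta<1/10$.

The continuous function $\mu$ vanishes at $0$ and never takes a value in $(34\eta,1/10]$. It follows that $\mu(1)\le34\eta$. ∎

Let $\Gamma$ be generated by the spatial translations and the reflection $x\mapsto-x$. It acts on $\mathscr X$, with the reflection also changing the sign of the flux component. The action is isometric and continuous, and $\mathcal F$ is equivariant. Averaging over translations kills the first component and makes the second constant in space. The reflection then kills the second component. So $\Gamma$ satisfies the hypothesis of the lemma.

Applying the lemma to a whole chain of approximations gives boundedness and convergence at once.

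**Proposition 5.4.** *Let $W^0=0,W^1,W^2,\dots$ be centred, jointly Gaussian trigonometric polynomials with $\Gamma$-invariant joint law. Put $\eta=\sum_{i\ge1}[W^i-W^{i-1}]$. Then*
$$\mathbb P\Big(\sum_{i\ge1}\|\mathcal F(W^i)-\mathcal F(W^{i-1})\|>\varepsilon_0\Big)\lesssim\eta.$$

*Proof.* By monotone convergence it suffices to treat $i\le L$, with a constant independent of $L$. Write $W^i=\Lambda^i\zeta$. Equip $\mathscr X^L$ with $\varepsilon_0^{-1}$ times the $\ell^1$ norm, and set
$$\Psi(z)=\big(\mathcal F(\Lambda^iz)-\mathcal F(\Lambda^{i-1}z)\big)_{i\le L}.$$
Assumption 1 of Lemma 5.3 holds by equivariance.

If $\|\Psi(z)\|\le1$, then every $Z^i=\Lambda^iz$ has $\|\mathcal F(Z^i)\|\le\varepsilon_0$. The $i$-th component of $D\Psi(z)\zeta$ is
$$D\mathcal F(Z^i)(W^i-W^{i-1})+\big(D\mathcal F(Z^i)-D\mathcal F(Z^{i-1})\big)W^{i-1}.$$
By Proposition 5.1 and $[W^{i-1}]\le\eta$, its expected norm is
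$$\lesssim[W^i-W^{i-1}]+\eta\,\|\mathcal F(Z^i)-\mathcal F(Z^{i-1})\|.$$
The sum over $i$ is $\lesssim\eta$. This verifies assumption 2, and Lemma 5.3 applies. ∎

*Proof of Theorem 1.2.* In case (S), first replace $V^N$ by its Fejér mean in time, of order $M_N\ge N$. For fixed $N$ these means converge uniformly, together with their spatial derivatives. We can therefore choose $M_N$ so that the replacement changes $\mathbb P_x^{V^N}$ by an amount tending to zero in probability, uniformly in $x$. In both cases $V^N$ is now a trigonometric polynomial on $\mathbb M$.

We have $[V^N-V]\to0$. In case (C) this is dominated convergence. In case (S) it follows from $\beta'<\beta$ and the mean-square continuity of each mode.

Consider a subsequence with $\sum_i[V^{N_i}-V]<\infty$. Along it, $V^{N_i}\to V$ almost surely as distributions. Let $\Pi_R$ be the projection onto spatial frequencies $|n|>R$, and put $W^i=\Pi_RV^{N_i}$. By dominated convergence,
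$$\eta_R=\sum_{i\ge1}[W^i-W^{i-1}]\longrightarrow0\qquad\text{as }R\to\infty.$$
By Proposition 5.4, with probability at least $1-C\eta_R$ the lifts $\mathcal F(W^i)$ have norm at most $\varepsilon_0$ and converge in $\mathscr X$. The low-frequency parts $g^i=V^{N_i}-W^i$ converge uniformly. On this event, $(\mathcal F(W^i),g^i)$ converges to an enhancement $\mathcal V$ of $V$, and Theorem 1.1 gives $\mathbb P_x^{V^{N_i}}\to\mathbb P^{\mathcal V}_x$ uniformly in $x$. Since $R$ is arbitrary, this happens almost surely for some $R$.

Two such subsequences, even from different regularisations, can be interlaced into one sequence with the same summability. Their limit laws therefore agree almost surely. Every subsequence has a further subsequence of this kind, so the full sequence converges in probability. ∎

### 5.3. Optimality of the condition

*Proof of Theorem 1.3.* Constants may now depend on $\lambda>0$ and $\sigma(1)$. Let $\iota=(1,0,\dots,0)$, $f=e_\iota$, and $u=(\lambda-\mathscr G^{V^N})^{-1}\bar f$. Since $V^N$ is divergence free, the energy identity gives $\|u\|_{H^1}\lesssim1$. Testing the equation gives
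$$\Big|\int u\,V^N\cdot\nabla\phi\Big|\lesssim\|\phi\|_{H^1}\qquad\text{for every smooth }\phi.\tag{5.9}$$

All sums below run over nonzero frequencies of modulus at most $N$. Put
$$\mu(n)=|n|^{-d}\sigma(|n|)^2,\qquad s(n)=1+\sum_{|q|\ge|n|}\mu(q),\qquad\kappa=\sum_n\frac{\mu(n)}{s(n)}.$$
The $\mu$-mass of each sphere is bounded. Summing sphere by sphere from the outside gives $\kappa\gtrsim\log(1+\sum_n\mu(n))$, which tends to infinity with $N$.

Choose
$$\phi=\sum_n\frac{\iota\cdot\hat V(n)}{s(n)|n|^2}\,e_{n+\iota}.$$
Then $\mathbb E\|\phi\|^2_{H^1}\lesssim\kappa$. By symmetry of the coordinates,
$$\mathbb E[V^N\cdot\nabla\phi]=2\pi i\,(1-1/d)\,\kappa f.$$

Let $Y=V^N\cdot\nabla\phi-\mathbb E[V^N\cdot\nabla\phi]$. By Wick's formula, $\mathbb E\|Y\|_{H^{-1}}^2\le2\,\mathbb E\|\tilde V^N\cdot\nabla\phi\|^2_{H^{-1}}$, where $\tilde V$ is an independent copy of $V$. Using $q\cdot\hat V(q)=0$, we obtain
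$$\mathbb E\|Y\|^2_{H^{-1}}\lesssim\sum_n\frac{\mu(n)}{s(n)^2|n|^2}\sum_q|q|^2\mu(q)\,\frac{\min(|n+\iota|,|q+n+\iota|)^2}{1+|q+n+\iota|^2}.$$
In the inner sum, the terms with $|q|\le4|n|$ contribute $\lesssim|n|^2$. The others contribute $\lesssim|n|^2s(n)$. Thus $\mathbb E\|Y\|^2_{H^{-1}}\lesssim\kappa$, and (5.9) yields
$$\mathbb E\Big|\int uf\Big|\lesssim\kappa^{-1/2}\longrightarrow0.$$

Under any subsequential limit of the averaged laws, we would then have $\int_0^\infty\lambda e^{-\lambda t}\,\mathbb E[f(X_0)\bar f(X_t)]\,\mathrm dt=0$ for every $\lambda>0$. But continuity of the paths makes this integral tend to $1$ as $\lambda\to\infty$, a contradiction. ∎

## 6. Construction of the polymer measure

We prove Theorem 1.4 in the critical framework, with $d\ge4$. For a smooth potential $\xi$, let $e^{U/2}$, with $\int U=0$, be the positive eigenfunction of $\frac12\Delta+\xi$, and let $E$ be its eigenvalue. Define
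$$\mathcal F_{\rm pol}(\xi)=\mathcal F(\tfrac12\nabla U)=(U,0).$$
The eigenvalue is simple, so this map is $C^1$ on finite-dimensional spaces of trigonometric polynomials.

**Proposition 6.1.** *Propositions 5.1 and 5.4 hold with $\mathcal F_{\rm pol}$ in place of $\mathcal F$ and $[\,\cdot\,]_{**}$ in place of $[\,\cdot\,]$, with $\Gamma$ the group of translations.*

*Proof.* Differentiate $\frac14\Delta U+\frac18|\nabla U|^2+\xi=E$ in the direction $h$. The derivative $w$ of $U$ satisfies $\nabla\cdot(\rho\nabla w)=4\rho(\dot E-h)$, where $\dot E=\int\rho h\big/\!\int\rho$. By (3.3),
$$\nabla w=4A_+^{-1}\rho^{-1}\mathcal Q\big(\rho(\dot E-h)\big).$$
The right-hand side is defined and holomorphic for complex $(U,0)$ of norm less than $2\varepsilon_0$. By (H1), (H4) and Proposition 3.2, it is uniformly bounded from $L^p$ to $L^q$ for
$$(p,q)=\big(2,\tfrac{2d}{d-2}\big)\qquad\text{and}\qquad(p,q)=\big(\tfrac{2d}3,2d\big).$$
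So $h\mapsto(2^{-k}S_k\nabla w)_k$ satisfies (5.5) up to a constant, with $\|h\|_p$ on the right. Cauchy's estimate gives the corresponding bound for differences.

Write $[W]_{**}^2=\sum_k\sigma_k^2$. Since $d\ge4$, the splitting (5.7) becomes
$$\|h'\|_2\le2^{l(2-d/2)}\sigma_l,\qquad\|h''\|_{2d/3}\lesssim2^{l/2}\tilde\sigma_l.$$
As before, each bound is at most a constant times $2^{l(1-d/q)}\tilde\sigma_l$ for the corresponding $q$. The rest of the proof of Lemma 5.2 is therefore unchanged, and Proposition 5.1 follows. Translations average $(U,0)$ to zero, so the proof of Proposition 5.4 applies on the subspace of such pairs. ∎

*Proof of Theorem 1.4.* As in Section 5.2, it suffices to prove almost sure convergence along subsequences with $\sum_i[\xi^{N_i}-\xi]_{**}<\infty$. By Proposition 6.1, almost surely there is $R$ such that the lifts $(U^i,0)=\mathcal F_{\rm pol}(\Pi_R\xi^{N_i})$ have norm at most $\varepsilon_0$ and converge to some $(U,0)$. The functions $g^i=(1-\Pi_R)\xi^{N_i}$ converge uniformly to some $g$.

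By Theorem 1.1, the laws $\mathbb P^i_x$ with drift $\frac12\nabla U^i$ converge to a law $\mathbb P_x$. Itô's formula and Girsanov's theorem give
$$\mathbb Q^{N_i}_{T,x}\propto e^{-U^i(X_T)/2}\exp\Big(\int_0^Tg^i(X_t)\,\mathrm dt\Big)\,\mathbb P^i_x.\tag{6.1}$$
The eigenvalue, which contains the divergent renormalisation, has disappeared into the normalising constant.

It remains to control the first factor in (6.1). The semigroup $P^i_t$ of $\mathbb P^i$, with generator $\mathscr G^i$, is Markov and symmetric with respect to $\rho^i=e^{U^i}$. Stein's analyticity theorem [St1, Chapter III] gives
$$\|\mathscr G^iP^i_Tf\|_{L^q(\rho^i)}\le C_qT^{-1}\|f\|_{L^q(\rho^i)},\qquad1<q<\infty,$$
with $C_q$ depending only on $q$. Combine this with Proposition 3.4 for $\lambda=1$, Hölder's inequality and (H1). Uniformly in $i$,
$$\|P^i_Tf\|_\infty\lesssim\|(1-\mathscr G^i)P^i_Tf\|_d\lesssim\|(1-\mathscr G^i)P^i_Tf\|_{L^{2d}(\rho^i)}\lesssim\|f\|_{L^{2d}(\rho^i)}\lesssim\|f\|_{4d}.$$
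The bound passes to the limit for continuous $f$. Hence $X_T$, viewed on $\mathbb T^d$, has a density under $\mathbb P_x$, and the bound holds for all $f\in L^{4d}$.

Now $e^{-U^i/2}\to e^{-U/2}$ in $L^{4d}$. Approximate the limit in $L^{4d}$ by a continuous function. The uniform bound just proved controls the error, so the right-hand side of (6.1) converges weakly to
$$e^{-U(X_T)/2}\exp\Big(\int_0^Tg(X_t)\,\mathrm dt\Big)\,\mathbb P_x.$$
This measure has finite, positive mass, and normalising it gives the polymer measure. Interlacing subsequences, as in Section 5.2, gives convergence in probability and independence of the regularisation. ∎

## References

[AL] M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization II, *Comm. Pure Appl. Math.* 42 (1989).

[BCD] H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.

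[BDM] I. Bailleul, N. V. Dang, A. Mouzard, Analysis of the Anderson operator, *Electron. J. Probab.* 30 (2025).

[BDGP] A. Balci, L. Diening, R. Giova, A. Passarelli di Napoli, Elliptic equations with degenerate weights, *SIAM J. Math. Anal.* 54 (2022).

[CC] G. Cannizzaro, K. Chouk, Multidimensional SDEs with singular drift and universal construction of the polymer measure with white noise potential, *Ann. Probab.* 46 (2018).

[CHZ] Z. Chen, Z. Hao, X. Zhang, Well-posedness for SDEs with logarithmical critical distributional drifts, arXiv:2609.02022.

[CLMS] R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, Compensated compactness and Hardy spaces, *J. Math. Pures Appl.* 72 (1993).

[CRW] R. Coifman, R. Rochberg, G. Weiss, Factorization theorems for Hardy spaces in several variables, *Ann. of Math.* 103 (1976).

[DD] F. Delarue, R. Diel, Rough paths and 1d SDE with a time dependent distributional drift: application to polymers, *Probab. Theory Related Fields* 165 (2016).

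[DS] Y. Deng, H. Shen, The four-dimensional Anderson model: a case study for critical SPDEs, arXiv:2607.10105.

[EK] S. Ethier, T. Kurtz, *Markov Processes: Characterization and Convergence*, Wiley, 1986.

[FMM] L. Ferdinand, S. Mackowiak, A. Minguella, Stochastic PDE construction of some non-local or non-translation-invariant Anderson operators in the full subcritical regime, arXiv:2610.05391.

[FIR] F. Flandoli, E. Issoglio, F. Russo, Multidimensional stochastic differential equations with distributional drift, *Trans. Amer. Math. Soc.* 369 (2017).

[GR] S. Gabriel, T. Rosati, Fluctuations in the weakly coupled 4D Anderson Hamiltonian, arXiv:2602.22509.

[GO] A. Gloria, F. Otto, An optimal variance estimate in stochastic homogenization of discrete elliptic equations, *Ann. Probab.* 39 (2011).

[GP] L. Gräfner, N. Perkowski, Weak well-posedness of energy solutions to singular SDEs with supercritical distributional drift, arXiv:2407.09046.

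[Ha] M. Hairer, A theory of regularity structures, *Invent. Math.* 198 (2014).

[HS] M. Hairer, R. Steele, The BPHZ theorem for regularity structures via the spectral gap inequality, *Arch. Ration. Mech. Anal.* 248 (2024).

[HZ] Z. Hao, X. Zhang, SDEs with supercritical distributional drifts, arXiv:2312.11145.

[HLW] I. Holmes, M. Lacey, B. Wick, Commutators in the two-weight setting, *Math. Ann.* 367 (2017).

[KV] D. Kinzebulatov, R. Vafadar, SDEs with critical general distributional drifts: sharp solvability and blow-ups, arXiv:2506.09244.

[KP] H. Kremp, N. Perkowski, Multidimensional SDE with distributional drift and Lévy noise, *Bernoulli* 28 (2022).

[LOR] A. Lerner, S. Ombrosi, I. Rivera-Ríos, On pointwise and weighted estimates for commutators of Calderón–Zygmund operators, *Adv. Math.* 319 (2017).

[LOTT] P. Linares, F. Otto, M. Tempelmayr, P. Tsatsoulis, A diagram-free approach to the stochastic estimates in regularity structures, *Invent. Math.* 237 (2024).

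[Ma] P. Mathieu, Zero white noise limit through Dirichlet forms, with application to diffusions in a random medium, *Probab. Theory Related Fields* 99 (1994).

[MZ] T. Matsuda, W. van Zuijlen, Anderson Hamiltonians with singular potentials, arXiv:2211.01199.

[MW] B. Muckenhoupt, R. Wheeden, Weighted norm inequalities for fractional integrals, *Trans. Amer. Math. Soc.* 192 (1974).

[Os] H. Osada, Diffusion processes with generators of generalized divergence form, *J. Math. Kyoto Univ.* 27 (1987).

[Pi] G. Pisier, Probabilistic methods in the geometry of Banach spaces, Lecture Notes in Math. 1206, Springer, 1986.

[St1] E. M. Stein, *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory*, Princeton, 1970.

[St2] E. M. Stein, *Harmonic Analysis*, Princeton, 1993.

[TV] B. Tóth, B. Valkó, Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$, *J. Stat. Phys.* 147 (2012).
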